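\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ac}{ac}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calI}{{\mathcal I}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbbm{1}}

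\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\bf Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}

\begin{document}

\title[Inverse problem for general Hankel operators]{The inverse spectral problem for general Hankel operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hankel matrix $\{\alpha_{n+m}\}$ of an arbitrary square summable sequence $\alpha$, assuming neither boundedness, nor self-adjointness, nor simplicity of the spectrum. We attach to it a spectral datum which consists of a spectral shift function $\xi$ and of a Schur function at each point of the spectrum, scalar on the singular part and $2\times2$ on the absolutely continuous part. We prove that this datum determines $\alpha$ through an explicit formula, and that it linearises the cubic Szeg\H{o} flow on the whole Hardy space. A datum comes from a Hankel operator if and only if it satisfies a trace formula, and for every $\xi$ such data form a dense $G_\delta$ set. For piecewise smooth data we give local necessary and sufficient conditions; the main one is that the zeros of an explicit dispersion function do not move with the spectral parameter.
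\end{abstract}

\maketitle

\section{Introduction}\label{sec.a}

\subsection{Hankel operators}

Let $\alpha=\{\alpha_n\}_{n=0}^\infty$ be a non-zero element of $\ell^2=\ell^2(\bbZ_+)$. The Hankel operator $\Gamma_\alpha$ is the matrix $\{\alpha_{n+m}\}_{n,m\geq0}$ taken on its maximal domain in $\ell^2$; it need not be bounded or self-adjoint. Let $S^*$ be the backward shift. We work with the anti-linear operators
$$
Hx=\Gamma_\alpha\overline x,\qquad Kx=\Gamma_{S^*\alpha}\overline x=S^*Hx .
$$
They are self-adjoint (Proposition~\ref{prp.A1}), and their squares $R=H^2=\Gamma_\alpha\Gamma_\alpha^*$ and $R_1=K^2$ are non-negative linear operators related by
$$
R_1=R-(\cdot,\alpha)\alpha .
$$
The spectral shift function $\xi_\alpha$ of the pair $R$, $R_1$ therefore belongs to
$$
\Xi=\{\xi\in L^1(0,\infty):\ 0\leq\xi\leq1,\ \xi\neq0\}
$$
and satisfies the trace formula
\begin{equation}
\sum_{n=0}^\infty\abs{\alpha_n}^2=\int_0^\infty\xi_\alpha(\lambda)\,d\lambda .
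\label{a1}
\end{equation}

G\'erard and Pushnitski \cite{GP15} proved that $\alpha\mapsto\xi_\alpha$ is a bijection from the non-zero bounded Hankel operators with $\Gamma_\alpha\geq0$, $\Gamma_{S^*\alpha}\geq0$ onto the compactly supported elements of $\Xi$. They asked what happens for unbounded operators, and which further spectral variables are needed when positivity is dropped and the spectrum may be multiple.

Such variables are known for compact operators \cite{GG14,GG17}, for operators $R$ with finite spectrum \cite{GP19}, and for bounded operators with simple spectrum \cite{GPT}. In the last case G\'erard, Pushnitski and Treil discovered that the spectral map is not surjective. Liang and Treil \cite{LT} treat all bounded Hankel operators. Their datum is an equivalence class of tuples of operators, which they make concrete in the compact case. For positive integral Hankel operators, see \cite{PT}. The problem of finding concrete data in the presence of multiple absolutely continuous spectrum is singled out in \cite[Section~1]{GPT} as a fundamental open question. Here we construct such data for all $\alpha\in\ell^2$ and study which of them occur.

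\subsection{The spectral data}

A function $\xi\in\Xi$ determines two finite measures $\rho$, $\rho_1$ on $[0,\infty)$ by
\begin{gather*}
\Delta(s)=\exp\int_0^\infty\frac{\xi(\lambda)}{\lambda-s}d\lambda,
\\
m(s)=\int\frac{d\rho(\lambda)}{\lambda-s}=1-\frac1{\Delta(s)},
\qquad
m_1(s)=\int\frac{d\rho_1(\lambda)}{\lambda-s}=\Delta(s)-1 .
\end{gather*}
For $\xi=\xi_\alpha$ these are the spectral measures of $R$ and $R_1$ corresponding to the vector $\alpha$. Their singular parts are mutually singular, and their densities $\rho'$, $\rho_1'$ are positive exactly on
$$
\Omega=\{\lambda>0:\ 0<\xi(\lambda)<1\},
$$
up to a null set. We choose $\Omega$ so that it carries neither singular part. There is a unitary operator $F:L^2(\rho)\to L^2(\rho_1)$ such that
\begin{equation}
\int\frac{(Ff)(\lambda)\,d\rho_1(\lambda)}{\lambda-s}=\Delta(s)\int\frac{f(\lambda)\,d\rho(\lambda)}{\lambda-s}.
\label{a2}
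\end{equation}
Moreover, $\lambda^{-1/2}\in L^2(\rho)$, and $F_1=\lambda^{1/2}F\lambda^{-1/2}$ extends to a contraction; see the Appendix. All these objects depend on $\xi$ only.

Put $\calE=L^2(\rho)\oplus L^2(\rho_1)$, and map its two components to $L^2(\bbR)$ by the partial isometries $\iota f=\chi_\Omega\sqrt{\rho'}f$ and $\iota_1f=\chi_\Omega\sqrt{\rho_1'}f$. A $2\times2$ matrix function of $\lambda$ acts on $\calE$ as follows: the diagonal entries act by multiplication, and an off-diagonal entry $b$ acts as $\iota_1^*b\iota$ or $\iota^*b\iota_1$. Off-diagonal entries are always set to zero outside $\Omega$. Every bounded operator in $\calE$ that commutes with multiplication by functions of $\lambda$ has this form.

\begin{definition}
Let $\calS(\xi)$ be the set of all functions
$$
\Theta(\lambda,z)=\begin{pmatrix}a(\lambda,z)&z\,b(\lambda,z)\\ b(\lambda,z)&d(\lambda,z)\end{pmatrix},
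$$
where $a$, $b$, $d$ are power series in $z\in\bbD$ with coefficients $a_n\in L^\infty(\rho)$, $b_n\in L^\infty(\Omega)$, $d_n\in L^\infty(\rho_1)$, such that $\Theta(z)=\Theta(\cdot,z)$ is a contraction in $\calE$ for all $z\in\bbD$. If $\rho_1(\{0\})>0$, we require $d(0,z)=1$. We endow $\calS(\xi)$ with the topology of convergence in measure of each coefficient.
\end{definition}

Thus $\Theta(\lambda,\cdot)$ is a $2\times2$ Schur function for $\lambda\in\Omega$. On the singular parts of $\rho$ and $\rho_1$ it reduces to the scalar Schur functions $a$ and $d$ respectively. The set $\calS(\xi)$ is convex, separable and completely metrisable.

Now let $\xi=\xi_\alpha$. On $X=\overline{\Ran H}$ we have the polar decompositions $H=JR^{1/2}$ and $K=J_1R_1^{1/2}$, where $J$ and $J_1$ are conjugations, i.e.\ anti-linear isometric involutions. The kernel of $K$ in $X$ is spanned by $\chi_{\{0\}}(R_1)\alpha$, and we let $J_1$ fix this vector. Let $P$ be the projection in $X$ onto the orthogonal complement of the cyclic subspace of $R$ generated by $\alpha$. We define $\Theta_\alpha$ by requiring that, for all Borel sets $\delta$,
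\begin{equation}
\begin{aligned}
\int_\delta a_n\,d\rho&=\bigl(\alpha,\ J(PJ_1PJ)^n\chi_\delta(R)\alpha\bigr),
\\
\int_\delta b_n\sqrt{\rho'\rho_1'}\,d\lambda&=\bigl(J_1PJ(PJ_1PJ)^n\chi_\delta(R)\alpha,\ \alpha\bigr),
\\
\int_\delta d_n\,d\rho_1&=\bigl(J_1(PJPJ_1)^n\chi_\delta(R_1)\alpha,\ \alpha\bigr).
\end{aligned}
\label{a3}
\end{equation}
We will see that $\Theta_\alpha\in\calS(\xi_\alpha)$. The pair $(\xi_\alpha,\Theta_\alpha)$ is the \emph{spectral datum} of $\alpha$, and we write
$$
\calR(\xi)=\{\Theta_\alpha:\ \xi_\alpha=\xi\}\subset\calS(\xi).
$$
The operators of \cite{GP15} have $\Theta_\alpha=I$. For those of \cite{GPT}, $b=0$ and $a$, $d$ are unimodular and independent of $z$. For compact operators, $a$ and $d$ are the Blaschke products of \cite{GG17}. The entry $b$ appears only on multiple absolutely continuous spectrum.

\subsection{Main results}

For $\Theta\in\calS(\xi)$ put
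$$
\Psi(z)=\begin{pmatrix}1&0\\0&z\end{pmatrix}\Theta(z),
\qquad
\bF=\begin{pmatrix}0&F^*\\F&0\end{pmatrix},
\qquad
\bF_1=\begin{pmatrix}0&F^*\\F_1&0\end{pmatrix}.
$$
The matrix $\Psi$ is symmetric, and $I-\bF_1\Psi(z)$ is invertible for $z\in\bbD$ (Lemma~\ref{lma.c1}). So every datum $(\xi,\Theta)$ defines a sequence by
\begin{equation}
\sum_{n=0}^\infty\alpha_nz^n=
\left(\Psi(z)\bigl(I-\bF_1\Psi(z)\bigr)^{-1}\binom{\1}{0},\ \binom{\lambda^{-1/2}}{0}\right)_{\calE}.
\label{a4}
\end{equation}

\begin{theorem}\label{thm.1}
\begin{enumerate}[\rm (i)]
\item
Every non-zero $\alpha\in\ell^2$ is recovered from $(\xi_\alpha,\Theta_\alpha)$ by \eqref{a4}. In particular, the spectral map is injective. The operator $\Gamma_\alpha$ is self-adjoint if and only if all $a_n$, $b_n$, $d_n$ are real.
\item
For all $\xi\in\Xi$ and $\Theta\in\calS(\xi)$, the sequence \eqref{a4} satisfies $\sum\abs{\alpha_n}^2\leq\int\xi\,d\lambda$. Equality holds if and only if $\Theta\in\calR(\xi)$.
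\end{enumerate}
\end{theorem}

The trace formula \eqref{a1} is therefore the only constraint on the data. By \cite{GPT} it can fail. Our second theorem, which is the hardest, shows that it holds for generic data, whatever the spectrum is.

\begin{theorem}\label{thm.2}
For every $\xi\in\Xi$, the set $\calR(\xi)$ is a dense $G_\delta$ subset of $\calS(\xi)$, and \eqref{a4} is a continuous bijection from $\calR(\xi)$ onto the isospectral set $\{\alpha\in\ell^2:\xi_\alpha=\xi\}$. The same is true if one restricts to real data and self-adjoint Hankel operators.
\end{theorem}

Next, we make the constraint explicit for a class of data that allows unbounded operators, infinitely many bands and eigenvalues, and any multiplicity.

\begin{definition}\label{def.ps}
A datum $(\xi,\Theta)$ is \emph{piecewise smooth} if the following conditions hold.
\begin{enumerate}[\rm (a)]
\item
$\Omega$ is open and $\xi\in C^\infty(\Omega)$.
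\item
Every $\lambda_0\in(0,\infty)\setminus\Omega$, apart from at most countably many \emph{thresholds}, has a left and a right neighbourhood on each of which $\xi\equiv0$ or $\xi\equiv1$. At a threshold, $\lim_{\lambda\to\lambda_0}\xi(\lambda)$ exists and equals $0$ or $1$.
\item
For each point of $\Omega$ there are an interval $\delta\subset\Omega$ around it and an open set $\calO\supset\bbD$, with $\bbT\setminus\calO$ of measure zero, such that $\Theta$ extends to a $C^\infty$ function on $\delta\times\calO$ which is analytic in $z$ and unitary for $z\in\bbT\cap\calO$.
\end{enumerate}
\end{definition}

For example, (c) holds for a smooth family of rational inner matrices of constant degree. Nothing is assumed about the behaviour of $\Theta$ at the thresholds, at zero or at infinity. Define the \emph{dispersion function}
\begin{equation}
D(\lambda,z)=1-2zb\cos\pi\xi+z^2b^2-zad .
\label{a5}
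\end{equation}

\begin{theorem}\label{thm.3}
A piecewise smooth datum comes from a Hankel operator if and only if both of the following conditions hold:
\begin{enumerate}[\rm (i)]
\item
$a(\lambda,\cdot)$ is inner at every atom of $\rho$, and $d(\lambda,\cdot)$ is inner at every atom of $\rho_1$;
\item
the zeros of $D(\lambda,\cdot)$ on the unit circle do not move with $\lambda\in\Omega$; that is, in the notation of {\rm(c)}, $\partial_\lambda D=0$ at every zero of $D$ in $\delta\times(\bbT\cap\calO)$.
\end{enumerate}
\end{theorem}

In particular, the Hankel operators for which the spectrum of $R$ has no accumulation point in $(0,\infty)$ are parametrised by $\xi$ and by one arbitrary inner function for each jump of $\xi$ in $(0,\infty)$. This extends the bijections of \cite{GG17,GP19}.

Finally, identify $\alpha$ with the function $\sum\alpha_nz^n$ in the Hardy space. By \cite{GP23}, the flow of the cubic Szeg\H{o} equation $i\partial_t\alpha=\Pi(\abs{\alpha}^2\alpha)$, where $\Pi$ is the Szeg\H{o} projection, extends continuously to all of $\ell^2$.

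\begin{theorem}\label{thm.4}
For every non-zero initial value in $\ell^2$, the cubic Szeg\H{o} flow acts on the spectral datum by
$$
(\xi,\ a,\ b,\ d)\mapsto(\xi,\ e^{-i\lambda t}a,\ b,\ e^{i\lambda t}d).
$$
Consequently:
\begin{enumerate}[\rm (i)]
\item
if the spectrum of $R$ has no accumulation point in $(0,\infty)$, then the solution is almost periodic in $\ell^2$;
\item
for every ergodic invariant Borel probability measure on $\ell^2$, the flow is measurably isomorphic to a translation flow on a compact abelian group.
\end{enumerate}
\end{theorem}

For compact Hankel operators, the linearisation and almost periodicity go back to G\'erard and Grellier \cite{GG17}.

Outside the piecewise smooth class, our necessary and sufficient condition is the trace formula, which is not pointwise in $\lambda$. Section~\ref{sec.i} shows that innerness is not sufficient in general, even for simple pure point spectrum. We do not know whether $\Theta_\alpha(\lambda,\cdot)$ is always inner for almost every $\lambda$ in the continuous spectrum.

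\subsection{Some ideas of the proofs}

The operators $R$ and $R_1$ agree outside the cyclic subspace of $\alpha$. We take two copies of this subspace, one for $R$ and one for $R_1$. On the enlarged space both conjugations commute with a single self-adjoint operator, and $\Theta$ is the transfer function of their product, in the sense of Liv\v{s}ic and Sz.-Nagy--Foias.

As in \cite{MPT,GP15,LT}, a datum comes from a Hankel operator when the powers of a certain contraction $T$ tend to zero. We compare $T$ with the unitary operator $W=J_1J$; the relevance of the absolutely continuous spectrum of $W$ was found in \cite{GPT}. The defect in the trace formula turns out to be the mass of a measure on $(0,\infty)$, which can be studied locally. A moving zero of $D$ produces a wave packet that keeps part of its norm forever.

Theorem~\ref{thm.2} uses a Baire category argument of the kind introduced by Simon \cite{Simon95}. The difficulty is density, because $\xi$ is merely measurable. A theorem of Wolff \cite{Wolff} lets us cut off $b$ so that $D$ becomes the symbol of a Fredholm operator. We then add two complex variables, use them to fix the zeros of $D$, and replace them by high powers of $z$, as is customary in transference arguments for analytic martingales.

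\subsection{Some notation}

Inner products are linear in the first argument, $e_n$ is the standard basis of $\ell^2$, and $\1$ is the constant function. Lebesgue measure on $\bbT$ is normalised. We write $\theta=\pi\xi$. The trace norm is $\norm{\cdot}_1$, and $A\approx B$ means that $A-B$ is compact. The results that we quote are stated in the Appendix.

\section{Direct spectral problem}\label{sec.b}

\subsection{Systems and their transfer functions}

\begin{definition}
A \emph{system} $(X,R,u,J,J_1)$ consists of a separable Hilbert space $X$, an injective self-adjoint operator $R\geq0$, a vector $u\neq0$ such that $R_1=R-(\cdot,u)u\geq0$, and conjugations $J$, $J_1$ which commute with the spectral projections of $R$, $R_1$ respectively. We require that $J_1$ fix $\chi_{\{0\}}(R_1)u$. Let $X_0$ be the cyclic subspace of $R$ generated by $u$, and let $X'=X\ominus X_0$. The system is \emph{minimal} if $X'$ contains no non-zero closed subspace invariant under both $J$ and $J_1$.
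\end{definition}

Let $\xi\in\Xi$ be the spectral shift function of the pair $R$, $R_1$. The subspace $X_0$ is also the cyclic subspace of $R_1$ generated by $u$, and $R=R_1$ on $X'$. We identify $X_0$ with $L^2(\rho)$ by $f(R)u\leftrightarrow f$. Then $F$ gives the spectral representation of $R_1$ on $X_0$. Put
$$
Z=L^2(\rho)\oplus X'\oplus L^2(\rho_1),\qquad N=\lambda\oplus R|_{X'}\oplus\lambda .
$$
The first two summands form $X$ with the operator $R$. The last two form, via $F$, another copy of $X$ with the operator $R_1$. Let $\wh J$ act as $J$ on the first two summands and as complex conjugation on the third. Let $\wh J_1$ act as $J_1$ on the last two summands and as complex conjugation on the first. Then
$$
V=\wh J_1\wh J
$$
is unitary and commutes with $N$. Let $P$ and $P_\calE=I-P$ be the projections onto $X'$ and $\calE$. The \emph{transfer function} of the system is
\begin{equation}
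\Theta(z)=P_\calE V(I-zPV)^{-1}|_\calE,\qquad z\in\bbD .
\label{b1}
\end{equation}
If $h\in\calE$ and $r=z(I-zPV)^{-1}PVh\in X'$, then
\begin{equation}
V(h+r)=\Theta(z)h+z^{-1}r .
\label{b2}
\end{equation}
Taking norms, we see that $\Theta(z)$ is a contraction. Also $(I-zV)(h+r)=h-z\Theta(z)h$, and so
\begin{equation}
(I-z\Theta(z))^{-1}=\sum_{n=0}^\infty z^nM_n,\qquad M_n=P_\calE V^n|_\calE .
\label{b3}
\end{equation}

\begin{theorem}\label{thm.b1}
The map which sends a system to $(\xi,\Theta)$ is a bijection from the unitary equivalence classes of minimal systems onto the set of all pairs with $\xi\in\Xi$ and $\Theta\in\calS(\xi)$. The entries of $\Theta$ are given by \eqref{a3}, with $u$ in place of $\alpha$.
\end{theorem}

\begin{proof}
\emph{Step 1: the form of $\Theta$.}
Let $f\in L^2(\rho)$ and $g\in L^2(\rho_1)$. Since $\wh JV=V^{-1}\wh J$ and $\wh J=V^{-1}\wh J_1$, we have
\begin{equation}
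\wh JV^n(f+g)=V^{-n}(V^{-1}\overline f+\overline g),\qquad n\in\bbZ .
\label{b4}
\end{equation}
As $\wh J$ is anti-unitary, this gives
\begin{equation}
(V^nf,g)=(V^{n+1}\overline g,\overline f).
\label{b5}
\end{equation}
The operators $M_n$ are matrix functions of $\lambda$, and \eqref{b5} says that $(M_n)_{21}=(M_{n+1})_{12}$. So the upper right entry of \eqref{b3} is $z$ times the lower left one. This property of a $2\times2$ matrix is preserved by inversion, and hence $\Theta$ has the required form. If $\rho_1(\{0\})>0$, then $V$ fixes $\chi_{\{0\}}\in L^2(\rho_1)$, so $d(0,z)=1$. Thus $\Theta\in\calS(\xi)$.

For $f\in L^2(\rho)\oplus X'$ we have $Vf=\overline{(I-P)Jf}+J_1PJf$, and for $g\in L^2(\rho_1)$ we have $Vg=J_1\overline g$. Inserting this into the Taylor coefficients $P_\calE V(PV)^n$ of \eqref{b1} gives \eqref{a3}.

\emph{Step 2: injectivity.}
Let $Z_0$ be the closed span of the subspaces $V^n\calE$, $n\in\bbZ$. By \eqref{b4} it is invariant under $\wh J$ and $\wh J_1=V\wh J$. So $Z\ominus Z_0$ is a subspace of $X'$ invariant under $J$ and $J_1$. Conversely, any such subspace reduces $V$ and is orthogonal to $Z_0$. Minimality is therefore equivalent to $Z_0=Z$.

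If two minimal systems have the same $(\xi,\Theta)$, then by \eqref{b3} the vectors $V^nh$, $h\in\calE$, have the same inner products in both. Matching these vectors gives a unitary operator which is the identity on $\calE$. It intertwines the operators $V$, the operators $N$ and, by \eqref{b4}, the conjugations. Its restriction to $X$ is the required equivalence.

\emph{Step 3: surjectivity.}
Given $\Theta\in\calS(\xi)$, define $M_n$ as the Taylor coefficients of $(I-z\Theta(z))^{-1}$, and let $M_{-n}=M_n^*$. Since $\Re(I-z\Theta(z))^{-1}\geq\frac12$, this sequence is positive definite. By Naimark's theorem \cite[Section~I.7]{SNF}, there is a unitary $V$ in a space $Z\supset\calE$, spanned by the $V^n\calE$, such that $M_n=P_\calE V^n|_\calE$. The $M_n$ commute with multiplication by $\chi_\delta$. Hence $V^nh\mapsto V^n\chi_\delta h$ defines the spectral measure of a self-adjoint operator $N\geq0$ commuting with $V$.

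The diagonal entries of $M_n$ are multiplication operators, so $(V^nf,f')=(V^n\overline{f'},\overline f)$ whenever $f$, $f'$ lie in the same component of $\calE$. The form of $\Theta$ gives \eqref{b5} for $n\geq0$, and complex conjugation then gives it for $-n-1$. These identities say precisely that \eqref{b4} defines an anti-linear isometry $\wh J$. It is an involution, commutes with the spectral projections of $N$, and satisfies $\wh JV=V^{-1}\wh J$. The same is then true of $\wh J_1=V\wh J$.

By \eqref{b4}, $\wh J$ is complex conjugation on $L^2(\rho_1)$ and $\wh J_1$ is complex conjugation on $L^2(\rho)$. Put $X'=Z\ominus\calE$, $X=L^2(\rho)\oplus X'$, $R=N|_X$ and $u=\1$. Let $J=\wh J|_X$, and let $J_1$ be the restriction of $\wh J_1$ to $X'\oplus L^2(\rho_1)$, transported to $X$ by $F$. The normalisation of $d(0,\cdot)$ shows that $V$ fixes $\chi_{\{0\}}\in L^2(\rho_1)$. This vector therefore spans $\Ker N$, so $R$ is injective and $J_1$ is correctly normalised. We have obtained a minimal system, and by \eqref{b3} its transfer function is $\Theta$.
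\end{proof}

The equality $Z_0=Z$ also shows that, for a minimal system, the spectral measure of $N$ is absolutely continuous with respect to $\rho+\rho_1$.

\subsection{The model contraction}

For any system put $H=JR^{1/2}$ and $K=J_1R_1^{1/2}$. These are self-adjoint anti-linear operators with a common domain. The operator $Q=F^*F_1\oplus I$ in $X$ is the contraction with $QR^{1/2}=R_1^{1/2}$. It satisfies $I-Q^*Q=(\cdot,q_0)q_0$, where $q_0=R^{-1/2}u=\lambda^{-1/2}$. Define
$$
T=J_1QJ,\qquad q=Jq_0,\qquad W=J_1J .
$$
Then
\begin{equation}
TH=K,\qquad Hq=u,\qquad \norm{Tf}^2=\norm f^2-\abs{(f,q)}^2 .
\label{b6}
\end{equation}
For $f,g\in\Dom H$ we have $(Hg,T^*f)=(Kg,f)=(Kf,g)$. Hence $T^*$ preserves $\Dom H$, and $HT^*=TH$ there. It follows that
\begin{equation}
HT^{*n}q=T^nu,\qquad (T^nu,f)=(T^nHf,q)\quad\text{for }f\in\Dom H .
\label{b7}
\end{equation}

A Hankel operator gives a system with $X=\overline{\Ran H}$ and $u=\alpha$, since $\Ker H\subset\Ker K$. Comparing \eqref{b6} with $S^*H=K$ and $He_0=\alpha$, we find that $T=S^*|_X$ and that $q$ is the projection of $e_0$ onto $X$. So in this case
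\begin{equation}
T^n\to0\text{ strongly},\qquad \alpha_n=(T^nu,q).
\label{b8}
\end{equation}
This system is minimal. Indeed, on a subspace of $X'$ invariant under $J$ and $J_1$ the operator $T$ coincides with the isometry $W$, and by \eqref{b8} the subspace is zero. By Theorem~\ref{thm.b1}, $\Theta_\alpha$ is well defined and belongs to $\calS(\xi_\alpha)$.

\section{Inverse spectral problem: uniqueness and the trace formula}\label{sec.c}

\begin{lemma}\label{lma.c1}
Let $A$ be a contraction in $\calE$ with zero diagonal blocks. Then $I-A\Psi(z)$ is invertible for all $z\in\bbD$. The same holds for the $2\times2$ matrices at a fixed $\lambda\in\Omega$.
\end{lemma}

\begin{proof}
At $z=0$ we have $(A\Psi(0))^2=0$. Let $z=w^2\neq0$. The function
$$
\widetilde\Psi(w)=\diag(w,1)\,\Psi(w^2)\diag(1,w^{-1})=\begin{pmatrix}wa&w^2b\\w^2b&wd\end{pmatrix}
$$
is analytic in $\bbD$, has norm at most $1/\abs w$, and vanishes at the origin. By the maximum principle and the Schwarz lemma, its norm is at most $\abs w$. It remains to note that $A\Psi(z)=\diag(1,w^{-1})A\widetilde\Psi(w)\diag(1,w)$.
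\end{proof}

Let $f=(x,r)\in L^2(\rho)\oplus X'$, and let $\overline y$ be the first component of $Jf$. Equivalently, $y$ is the first component of $V(x,r,g)$ for any $g\in L^2(\rho_1)$. Since $F$ and $F_1$ commute with complex conjugation, the definition of $V$ gives
\begin{align}
Tf&=(x',r'),&&\text{where}\quad V(x,r,F_1y)=(y,r',Fx'),
\label{c1}
\\
Wf&=(x'',r''),&&\text{where}\quad V(x,r,Fy)=(y,r'',Fx'').
\label{c2}
\end{align}

\begin{lemma}\label{lma.c2}
For any system, minimal or not, the sequence \eqref{a4} is $\alpha_n=(T^nu,q)$. Moreover, for $x\in L^2(\rho)$,
\begin{equation}
\bigl((I-zW)^{-1}x,x\bigr)=\bigl((I-\bF\Psi(z))^{-1}(x,0),(x,0)\bigr).
\label{c3}
\end{equation}
\end{lemma}

\begin{proof}
Write $T^nu=(x_n,r_n)$, let $y_n$ correspond to this vector as above, and put $h_n=(x_n,F_1y_n)$. Denote the generating functions by $x(z)$, $r(z)$, $y(z)$, $h(z)$. Since $r_0=0$, \eqref{c1} gives $r(z)=zPV(h(z)+r(z))$. By \eqref{b2},
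\begin{equation}
\sum_{n=0}^\infty z^n(y_n,Fx_{n+1})=\Theta(z)h(z).
\label{c4}
\end{equation}
Thus $\Psi h=(y,F(x-\1))$, and so $(I-\bF_1\Psi)h=(\1,0)$. Finally,
$$
(T^nu,q)=(q_0,JT^nu)=\int y_n\lambda^{-1/2}d\rho .
$$
This is \eqref{a4}. The same calculation with \eqref{c2} gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
(i) The inversion formula follows from \eqref{b8} and Lemma~\ref{lma.c2}. Replacing $\alpha$ by $\overline\alpha$ preserves $\xi_\alpha$ and conjugates the right sides of \eqref{a3}. By injectivity, $\alpha$ is real if and only if its datum is real.

(ii) Take the minimal system with the datum $(\xi,\Theta)$. By \eqref{b6}, the operator $Uf=\{(T^nf,q)\}_{n\geq0}$ is a contraction from $X$ to $\ell^2$. It satisfies $UT=S^*U$ and $Uu=\alpha$, and
\begin{equation}
\int\xi\,d\lambda=\norm u^2=\sum_{n=0}^\infty\abs{\alpha_n}^2+\lim_{n\to\infty}\norm{T^nu}^2 .
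\label{c5}
\end{equation}
This proves the inequality. If $\Theta\in\calR(\xi)$, equality holds by \eqref{b8}.

Conversely, suppose that $T^nu\to0$. Then $U$ preserves the norm of each $T^nu$, so $U^*UT^nu=T^nu$. Denote the anti-linear Hankel operators of $\alpha$ by $H_\alpha$, $K_\alpha$. By \eqref{b7},
$$
HU^*e_n=HT^{*n}q=T^nu=U^*S^{*n}\alpha=U^*H_\alpha e_n,
$$
and likewise $KU^*e_n=U^*K_\alpha e_n$. Finite sequences form a core for $H_\alpha$ and $K_\alpha$ (Proposition~\ref{prp.A1}), so $U^*H_\alpha\subset HU^*$ and $U^*K_\alpha\subset KU^*$.

All four operators are self-adjoint for the real parts of the inner products. Hence $U^*$ and $U$ intertwine their bounded Borel functions, and $U^*U$ commutes with the bounded Borel functions of $H$ and $K$. The subspace $\Ker(I-U^*U)$ contains $u$, and hence $X_0$. It is invariant under $J=\sign H$. It is also invariant under $J_1$, because the range of $J_1-\sign K$ lies in $X_0$. By minimality its orthogonal complement is zero, so $U$ is an isometry.

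The range of $U$ contains all $H_\alpha e_n=UT^nu$, and it is orthogonal to $\Ker H_\alpha$ because $H$ is injective. Therefore $U$ is a unitary equivalence between our system and that of $\alpha$, and $(\xi_\alpha,\Theta_\alpha)=(\xi,\Theta)$.
\end{proof}

\section{The defect measure}\label{sec.d}

Fix a datum and its minimal system. Let $\nu$ be a weak limit point, as $n\to\infty$, of the measures
$$
\delta\mapsto\norm{\chi_\delta(R)T^nu}^2
$$
on the compact space $[0,\infty]$. By \eqref{c5} and Theorem~\ref{thm.1},
$$
\Theta\in\calR(\xi)\quad\Longleftrightarrow\quad\nu=0 .
$$
By \eqref{b7}, $\norm{\chi_{[0,\eps)}(R)T^nu}^2\leq\eps$. Hence
\begin{equation}
\nu(\{0\})=0 .
\label{d1}
\end{equation}

\subsection{Comparison with $W$}

Put $\varphi_t(\lambda)=\lambda/(\lambda+t)$ and $\varphi=\varphi_1$. The operator $\varphi_t(R)-\varphi_t(R_1)$ has rank one, and by the resolvent identity
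\begin{equation}
\norm{\varphi_t(R)-\varphi_t(R_1)}_1\leq\min\{1,\norm u^2/t\},\qquad t>0 .
\label{d2}
\end{equation}
Let $X_{\ac}$ be the absolutely continuous subspace of $W$.

\begin{lemma}\label{lma.d1}
\begin{enumerate}[\rm (i)]
\item
There is $g\in X_{\ac}$ such that $\varphi(R)T^nu-W^ng\to0$. In particular, $X_{\ac}=\{0\}$ implies $\Theta\in\calR(\xi)$.
\item
If $\Theta\in\calR(\xi)$, then $\varphi(R)W^nf\to0$ for all $f\in X_{\ac}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sqrt\lambda=\frac1\pi\int_0^\infty\varphi_t(\lambda)t^{-1/2}dt$, the estimate \eqref{d2} shows that $R^{1/2}-R_1^{1/2}$ extends to a trace class operator $B$. From $Q^*R_1^{1/2}=Q^*Q(R_1^{1/2}+B)$ we get
$$
Q^*\varphi(R_1)=Q^*Q\bigl(\varphi(R_1)+BR_1^{1/2}(R_1+I)^{-1}\bigr).
$$
So $\varphi(R_1)Q-\varphi(R_1)$ is trace class. Modulo the trace class, therefore,
$$
\varphi(R)T\equiv J_1\varphi(R_1)QJ\equiv J_1\varphi(R)J=W\varphi(R).
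$$

Let $\calT$ be the minimal unitary dilation of $T$, and let $P_X$ be the projection onto $X$ in the dilation space. The operator $I-Q^*Q$ has rank one and $\dim\Ker Q^*\leq1$. Hence $I-TT^*$ has finite rank, and so does $P_X\calT-TP_X$. Thus, for $L=\varphi(R)P_X$, the operators $WL-L\calT$ and $\calT L^*-L^*W$ are trace class.

(i) For $f\in\Dom H$, the sequence $(\calT^nu,f)=(T^nHf,q)$, $n\geq0$, is square summable. By the F.~and M.~Riesz theorem, the complex spectral measure of $\calT$ for the pair $u$, $f$ is absolutely continuous. Letting $f\to u$, we see that $u$ lies in the absolutely continuous subspace of $\calT$. By Pearson's theorem (Proposition~\ref{prp.A2}), $W^{-n}L\calT^nu$ converges to some $g\in X_{\ac}$. If $g=0$, then $\varphi^2\nu=0$, and $\nu=0$ by \eqref{d1}.

(ii) By the same theorem, $\varphi(R)W^nf-\calT^nf'\to0$ for some $f'$. The subspaces $\calT^kX$, $k\in\bbZ$, span the dilation space, and $T^n\to0$ strongly. Hence $P_X\calT^nf'\to0$.
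\end{proof}

In what follows $g$ is the vector from Lemma~\ref{lma.d1}(i). Thus $\varphi^2\nu$ is a limit point of the spectral measures of $R$ corresponding to the vectors $W^ng$.

\subsection{Infinity, thresholds and eigenvalues}

For a bounded real function $\psi$ we have
\begin{equation}
W^*\psi(R)W-\psi(R)=W^*\bigl(\psi(R)-\psi(R_1)\bigr)W+J\bigl(\psi(R_1)-\psi(R)\bigr)J .
\label{d3}
\end{equation}

\begin{lemma}\label{lma.d2}
We have $\nu(\{\lambda_0\})=0$ for $\lambda_0=\infty$, and for every $\lambda_0>0$ at which $\xi$ has the limit $0$ or $1$.
\end{lemma}

\begin{proof}
We first find continuous functions $\psi_j:[0,\infty]\to[0,1]$ with
$$
\psi_j(\lambda_0)=1,\qquad\psi_j(R)\to0\text{ strongly},\qquad\norm{\psi_j(R)-\psi_j(R_1)}_1\to0 .
$$
For $\lambda_0=\infty$ take $\psi_j=\varphi_j$. Otherwise put $s=\lambda_0+i/j$ and $\psi_j(\lambda)=j^{-1}\Im(\lambda-s)^{-1}$. The resolvent difference has rank one, and
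$$
j^{-1}\norm{(R-s)^{-1}-(R_1-s)^{-1}}_1=\bigl(\Im m(s)\,\Im m_1(s)\bigr)^{1/2}=\sin\arg\Delta(s).
$$
This tends to zero, since $\arg\Delta$ is the Poisson integral of $\pi\xi$. An atom of $\rho$ or $\rho_1$ at $\lambda_0$ would give $\arg\Delta(s)\to\pi/2$. So $\lambda_0$ is not an eigenvalue of $R$, and $\psi_j(R)\to0$ strongly.

Suppose that the spectral measure of $W$ for a vector $f$ has a density bounded by $C$. Then $\sum_n\abs{(W^nf,v)}^2\leq C\norm v^2$ for all $v$, and so $\sum_n\abs{(BW^nf,W^nf)}\leq C\norm B_1$ for all trace class $B$. Summing a telescoping series and using \eqref{d3}, we obtain
$$
\sup_{n\geq0}\,(\psi_j(R)W^nf,W^nf)\leq(\psi_j(R)f,f)+2C\norm{\psi_j(R)-\psi_j(R_1)}_1\to0 .
$$
Such vectors $f$ are dense in $X_{\ac}$, so the left side tends to zero for $f=g$ as well. Hence $\int\psi_j\varphi^2d\nu\to0$.
\end{proof}

\begin{lemma}\label{lma.d3}
Let $\lambda_0>0$ be an atom of $\rho$ or of $\rho_1$, and let $\psi$ be $a(\lambda_0,\cdot)$ or $d(\lambda_0,\cdot)$ accordingly. If $\psi$ is inner, then $\chi_{\{\lambda_0\}}(R)T^nu\to0$. If $\Theta\in\calR(\xi)$, then $\psi$ is inner.
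\end{lemma}

\begin{proof}
Let $E=\chi_{\{\lambda_0\}}(N)$; the space $E\calE$ is one-dimensional. In the notation of Lemma~\ref{lma.c2}, let $\beta_n$ and $\gamma_n$ be the coordinates of $Eh_n$ and $E(y_n,Fx_{n+1})$ with respect to a unit vector. By \eqref{c4} and \eqref{c1},
$$
\gamma(z)=\psi(z)\beta(z),\qquad\norm{Er_n}^2=\sum_{k<n}\bigl(\abs{\beta_k}^2-\abs{\gamma_k}^2\bigr).
$$
For an atom of $\rho$, the sequence $\beta_n$ is a non-zero multiple of $(T^nu,v)=(T^nHv,q)$, where $v=\chi_{\{\lambda_0\}}(R)u$. For an atom of $\rho_1$, the sequence $\gamma_n$ is a non-zero multiple of $(T^{n+1}u,v)=(T^nKv,q)$, where $v=\chi_{\{\lambda_0\}}(R_1)u$. So one of the two sequences is in $\ell^2$. Since $r_n$ is bounded, both are. Therefore
$$
\lim_{n\to\infty}\norm{\chi_{\{\lambda_0\}}(R)T^nu}^2=\int_\bbT(1-\abs\psi^2)\abs\beta^2 .
$$
This gives the first claim. If $\Theta\in\calR(\xi)$, the limit is zero, and the two sequences above are $Hv\neq0$ and $Kv\neq0$. Hence $\beta$ is a non-zero function in the Hardy space, and $\abs\psi=1$ a.e.
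\end{proof}

\begin{remark*}
For a Hankel operator, the relation $\gamma=\psi\beta$ reads $\sqrt{\lambda_0}\,v(z)=a(\lambda_0,z)(Hv)(z)$ or $(Kv)(z)=\sqrt{\lambda_0}\,d(\lambda_0,z)v(z)$. These are the relations that define the inner functions of \cite{GG17,GP19}.
\end{remark*}

\section{The operator $F$ modulo compact operators}\label{sec.e}

Let $\Pi_\pm$ be the projections in $L^2(\bbR)$ onto the Hardy spaces $H^2_\pm$ of the upper and lower half-planes. Let $QC$ be the $C^*$-algebra of all $\psi\in L^\infty(\bbR)$ with $\psi\Pi_+\approx\Pi_+\psi$. It contains the continuous functions on $\bbR\cup\{\infty\}$.

For $f\in L^2(\rho)$, let $C_\pm f$ be the boundary values of $(2\pi i)^{-1}\int f\,d\rho/(\lambda-s)$ from the two half-planes. On $\Omega$ we have $\Delta(\lambda\pm i0)=\abs\Delta e^{\pm i\theta}$ and $\rho_1'=\abs\Delta^2\rho'$. The jump formula for Cauchy integrals and \eqref{a2} give, a.e.\ on $\Omega$,
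\begin{equation}
\sqrt{\rho'}\,\iota f=C_+f-C_-f,\qquad
\sqrt{\rho'}\,\iota_1Ff=e^{i\theta}C_+f-e^{-i\theta}C_-f .
\label{e1}
\end{equation}
On $\Omega$ define
$$
k=\frac{m(\lambda+i0)+i}{\sqrt{\rho'}},\qquad k_1=\frac{m_1(\lambda+i0)+i}{\sqrt{\rho_1'}} .
$$
Let $\calI_0$ be the set of functions which vanish outside $\Omega$ and whose products with each of
\begin{equation}
1,\quad e^{i\theta},\quad e^{-i\theta},\quad k,\quad\overline k,\quad k_1,\quad\overline{k_1}
\label{e2}
\end{equation}
belong to $QC$. Its closure $\calI$ is a closed self-adjoint ideal of $QC$. Each element of $\calI$ is a product of two elements of $\calI$. It follows that $\calI$ is invariant under multiplication by $e^{\pm i\theta}$, and hence by all continuous functions of $\xi$. Elements of $\calI$ act as zero on the singular parts of $\rho$ and $\rho_1$. If $\Omega$ is open and $\xi$ is smooth there, then the functions \eqref{e2} are smooth on $\Omega$, so $C_c(\Omega)\subset\calI$.

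\begin{lemma}\label{lma.e1}
Put $\Lambda_\pm=e^{\pm i\theta}\Pi_++e^{\mp i\theta}\Pi_-$. For $\psi\in\calI$,
\begin{equation}
\psi\iota_1F\approx\psi\Lambda_+\iota,\qquad\psi\iota F^*\approx\psi\Lambda_-\iota_1 .
\label{e3}
\end{equation}
For $\psi\in C[0,\infty]+\calI$ we have $\psi F\approx F\psi$.
\end{lemma}

\begin{proof}
The operators $Y_\pm f=C_\pm f/(m(\cdot\pm i0)\pm i)$ are bounded from $L^2(\rho)$ to $H^2_\pm$. To see this, let $A=\lambda-i(\cdot,\1)\1$ and $v(t)=(e^{-itA}f,\1)$. Then $\frac d{dt}\norm{e^{-itA}f}^2=-2\abs{v(t)}^2$, so $2\int_0^\infty\abs v^2dt\leq\norm f^2$. By the resolvent identity,
$$
\int_0^\infty e^{ist}v(t)\,dt=\frac1{m(s)+i}\int\frac{f\,d\rho}{\lambda-s},\qquad\Im s>0 .
$$
This proves the claim for $Y_+$, and complex conjugation gives it for $Y_-$.

It suffices to prove \eqref{e3} for $\psi\in\calI_0$. By \eqref{e1}, $\psi\iota=\psi kY_+-\psi\overline kY_-$. Applying $\Pi_\pm$ and commuting, we find
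$$
\psi kY_+\approx\psi\Pi_+\iota,\qquad-\psi\overline kY_-\approx\psi\Pi_-\iota .
$$
Substitution into the second formula in \eqref{e1} gives the first relation in \eqref{e3}. The second follows in the same way, after exchanging $\rho$ with $\rho_1$ and $\Delta$ with $1/\Delta$.

For $\psi\in\calI$, the first relation gives $\psi F\approx\iota_1^*\psi\Lambda_+\iota$. The adjoint of the second, written for $\overline\psi$, gives
$$
F\psi\approx\iota_1^*(\Pi_+e^{i\theta}\psi+\Pi_-e^{-i\theta}\psi)\iota\approx\iota_1^*\psi\Lambda_+\iota .
$$
For $\psi\in C[0,\infty]$, the operator $\psi(R)-\psi(R_1)$ is compact by \eqref{d2} and the Weierstrass theorem.
\end{proof}

For a symmetric matrix function $\Phi$ of $\lambda$, put
$$
D[\Phi]=1-2\Phi_{12}\cos\theta-\det\Phi .
$$
The dispersion function \eqref{a5} is $D[\Psi(z)]$.

\begin{lemma}\label{lma.e2}
Let $\Phi$ be symmetric, with $\Phi_{12}\in\calI$ and $\Phi_{11},\Phi_{22}\in C[0,\infty]+\calI$. Then there is a bounded operator $B$ in $\calE$ such that
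$$
B(I-\bF\Phi)\approx(I-\bF\Phi)B\approx D[\Phi].
$$
In particular, $I-\bF\Phi$ is Fredholm if $D[\Phi]$ is bounded away from zero.
\end{lemma}

\begin{proof}
Write $\beta=\Phi_{12}$ and $G=\iota^*\iota_1F$. By Lemma~\ref{lma.e1}, $G$ commutes with $C[0,\infty]+\calI$ modulo compact operators, and
$$
\diag(I,F^*)\,(I-\bF\Phi)\diag(I,F)\approx
\begin{pmatrix}I-\beta G^*&-\Phi_{22}\\-\Phi_{11}&I-\beta G\end{pmatrix}.
$$
We have $\beta^2GG^*=\beta^2$ and $G^*\beta^2G=F^*\beta^2F\approx\beta^2$. So the four entries commute modulo compact operators. By \eqref{e3},
$$
\beta(G+G^*)\approx\iota^*\beta(\Lambda_++\Lambda_-)\iota=2\beta\cos\theta .
$$
Hence the determinant of the matrix, modulo compact operators, is $D[\Phi]$. Take for $B$ the adjugate matrix, conjugated back by $\diag(I,F)$, and note that $D[\Phi]\in C[0,\infty]+\calI$.
\end{proof}

\section{Inverse spectral problem: piecewise smooth data}\label{sec.f}

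Here we prove Theorem~\ref{thm.3}. Let $\delta$ and $\calO$ be as in Definition~\ref{def.ps}(c). Shrinking $\delta$, we take it compact.

\subsection{Preparations}

The contraction $PV$ in $\chi_\delta(N)X'$ is completely non-unitary, because its unitary part would reduce $V$ and be orthogonal to $\calE$. By Proposition~\ref{prp.A3},
\begin{equation}
I-\zeta PV\ \text{ is invertible in }\chi_\delta(N)X'\ \text{ for }\zeta\in\bbT\cap\calO .
\label{f1}
\end{equation}
So \eqref{b2} remains valid at these points for $h\in\chi_\delta\calE$.

For $\lambda\in\delta$ put
$$
A_\pm=\begin{pmatrix}0&e^{\mp i\theta}\\e^{\pm i\theta}&0\end{pmatrix},\qquad\text{so that}\quad D=\det(I-A_\pm\Psi).
$$
The matrix $I-A_\pm\Psi$ never vanishes, since $\Psi$ is symmetric and $A_\pm=A_\pm^{-1}$ is not. In $\bbD$ it has an inverse (Lemma~\ref{lma.c1}) with positive real part, so the inverse is $O((1-\abs z)^{-1})$. By Cramer's rule, the zeros of $D(\lambda,\cdot)$ on $\bbT\cap\calO$ are simple.

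On $\bbT\cap\calO$ the matrix $\Psi$ is symmetric and unitary, which gives $\overline D=-D/\det\Psi$. So the zeros near this set are symmetric under reflection in $\bbT$, and a simple zero cannot leave $\bbT$. Thus, near each of its points, the zero set of $D$ in $\delta\times(\bbT\cap\calO)$ is the graph of a smooth function $\zeta(\lambda)=e^{i\omega(\lambda)}$. Condition (ii) of the theorem says that $\omega'=0$.

\subsection{Necessity}

Let $\Theta\in\calR(\xi)$. Condition (i) is Lemma~\ref{lma.d3}. Suppose that (ii) fails. Then $\pm\omega'<0$ on some interval $\delta'\subset\delta$, for one choice of sign, which we fix. By \eqref{f1}, we can take $\delta'$ so short that $I-\zeta(N)PV$ is invertible in $\chi_{\delta'}(N)X'$.

We regard functions on $\delta'$ as elements of $L^2(\rho)$ or $L^2(\rho_1)$ by means of $\iota^*$ or $\iota_1^*$. By \eqref{e1}, the compression of $F$ to $\delta'$ is $(\rho')^{-1/2}\Lambda_+(\rho')^{1/2}$. For $v\in C_c^\infty(\delta')$, integration by parts gives $\norm{\Pi_\mp(\zeta^{-n}v)}=O(n^{-\infty})$. Hence
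$$
\bigl(F(\zeta^{-n}v),\ \zeta^{-n}e^{\pm i\theta}v\bigr)=\norm v^2+O(n^{-\infty}),
$$
and the same holds for $F_1=\lambda^{1/2}F\lambda^{-1/2}$. Both operators are contractions, so
\begin{equation}
F(\zeta^{-n}v)=\zeta^{-n}e^{\pm i\theta}v+O(n^{-\infty}),\qquad
F_1(\zeta^{-n}v)=\zeta^{-n}e^{\pm i\theta}v+O(n^{-\infty}).
\label{f2}
\end{equation}

The kernel of $I-A_\pm\Psi(\lambda,\zeta(\lambda))$ is one-dimensional and depends smoothly on $\lambda$. Choose a non-zero section $h=(x,e^{\pm i\theta}y)$ of it with $x,y\in C_c^\infty(\delta')$. Then $\Psi h=(y,e^{\pm i\theta}x)$. Put $r=\zeta(N)(I-\zeta(N)PV)^{-1}PVh$. Since $\zeta(N)$ commutes with $P$ and $V$, we may use it in place of $z$ in \eqref{b2}:
$$
V(x,r,e^{\pm i\theta}y)=(y,\ \zeta^{-1}r,\ \zeta^{-1}e^{\pm i\theta}x).
$$
Note that $(x,r)\neq0$, as otherwise $y=0$ and $h=0$. Put $f_n=\zeta(R)^{-n}(x,r)$. Multiplying the last identity by $\zeta(N)^{-n}$ and using \eqref{c1} and \eqref{f2}, we obtain
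$$
\norm{Tf_n-f_{n+1}}=O(n^{-\infty}).
$$
All $f_n$ have the same non-zero norm. So, for large $n$, the vectors $T^jf_n$ do not tend to zero as $j\to\infty$. This contradicts \eqref{b8}.

\subsection{Sufficiency}

Assume (i) and (ii). By \eqref{d1} and Lemma~\ref{lma.d2}, $\nu$ has no mass at $0$, at $\infty$, or on the countable set of thresholds. Near any other point outside $\Omega$, the measure $\rho+\rho_1$ consists of at most one atom, so $\nu$ vanishes there by Lemma~\ref{lma.d3}. It remains to show that $\nu$ vanishes in the interior of $\delta$.

By \eqref{d3}, $\varphi(R)$ and $W^*$ commute modulo compact operators. So $R$ and $W^*$ have a joint essential spectrum in $[0,\infty]\times\bbT$. We claim that it contains no point $(\lambda_0,\zeta)$ with $\lambda_0$ interior to $\delta$, $\zeta\in\bbT\cap\calO$ and $D(\lambda_0,\zeta)\neq0$.

Otherwise there is an orthonormal sequence $f_j=(x_j,r_j)$ with
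$$
(\varphi(R)-\varphi(\lambda_0))f_j\to0,\qquad(I-\zeta W)f_j\to0 .
$$
Let $y_j$ be as in \eqref{c2} and put $h_j=(x_j,Fy_j)$. The vectors $h_j$ and $r_j$ tend weakly to zero. By Lemma~\ref{lma.e1}, $(\chi(N)-\chi(\lambda_0))(h_j+r_j)\to0$ for all $\chi\in C[0,\infty]$. Take $\chi$ supported in the interior of $\delta$, with $\chi(\lambda_0)=1$. By \eqref{c2},
$$
V\chi(N)(h_j+r_j)=(y_j,\ \zeta^{-1}r_j,\ \zeta^{-1}Fx_j)+o(1).
$$
The middle component and \eqref{f1} give $r_j=\zeta(I-\zeta PV)^{-1}PV\chi h_j+o(1)$. The other components and \eqref{b2} then give
$$
\chi\Psi(\zeta)h_j=(y_j,Fx_j)+o(1)=\bF h_j+o(1).
$$
Thus $(I-\bF\Phi)h_j\to0$ for $\Phi=\chi\Psi(\zeta)$. By Lemma~\ref{lma.e2}, $D[\Phi]h_j\to0$. The function $D[\Phi]$ is continuous and non-zero at $\lambda_0$, so $h_j\to0$. Then $r_j\to0$ and $f_j\to0$, a contradiction. The claim is proved.

Let $\Sigma$ be the union of $\bbT\setminus\calO$ and of the zeros of $D(\lambda,\cdot)$ on $\bbT\cap\calO$ for all $\lambda\in\delta$. This set is closed. By (ii) there are only countably many such zeros, so $\Sigma$ has measure zero. By the claim, $\chi(R)\psi(W^*)$ is compact whenever $\chi$ is continuous and supported in the interior of $\delta$, and $\psi\in C_c(\bbT\setminus\Sigma)$. Since $g\in X_{\ac}$, the vectors $\psi(W^*)g$ approximate $g$, and $W^ng\to0$ weakly. Hence $\chi(R)W^ng\to0$, and $\nu$ vanishes in the interior of $\delta$. Theorem~\ref{thm.3} is proved. \qed

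\section{Inverse spectral problem: generic surjectivity}\label{sec.g}

Here we prove Theorem~\ref{thm.2}. Fix $\xi\in\Xi$.

\subsection{Reduction to an approximation lemma}

Convergence in $\calS(\xi)$ is strong convergence of the Taylor coefficients of $\Psi$. Since $\bF\Psi(0)$ and $\bF_1\Psi(0)$ are nilpotent, each Taylor coefficient of \eqref{a4} or \eqref{c3} involves only finitely many products of coefficients of $\Psi$. It is therefore continuous in $\Theta$.

So $\sum\abs{\alpha_n}^2$ is lower semicontinuous, and $\calR(\xi)$ is a $G_\delta$ set by Theorem~\ref{thm.1}(ii). On $\calR(\xi)$ the norm of $\alpha$ is constant, so the map $\Theta\mapsto\alpha$ is continuous into $\ell^2$. It remains to prove density.

For $x\in L^2(\rho)$, let $\mu_x$ be the spectral measure of $W^*$ corresponding to $x$. It depends weakly continuously on $\Theta$. By \eqref{c3}, its Poisson integral at $z\in\bbD$ equals
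\begin{equation}
\norm h^2-\norm{\Psi(z)h}^2,\qquad h=(I-\bF\Psi(z))^{-1}(x,0).
\label{g1}
\end{equation}
For a positive measure $\mu$ on $\bbT$ put
$$
\ac(\mu)=\int_\bbT\min\{1,\mu'\}=\inf\Bigl\{\int f\,d\mu+\int_\bbT(1-f):\ f\in C(\bbT),\ 0\leq f\leq1\Bigr\}.
$$
This functional is upper semicontinuous, and it vanishes exactly on singular measures.

\begin{lemma}\label{lma.g1}
For every unit vector $x\in L^2(\rho)$ and every $\eps>0$, the open set $\{\Theta:\ac(\mu_x)<\eps\}$ is dense in $\calS(\xi)$. The same holds within the set of real data.
\end{lemma}

By this lemma and Baire's theorem, for a dense set of $\Theta$ the measures $\mu_x$ are singular for all $x$ in a basis of $L^2(\rho)$. For such $\Theta$ we have $X_{\ac}\subset X'$. Since $JWJ=J_1WJ_1=W^{-1}$, the vectors $f$, $Jf$ and $J_1f$ have the same spectral measure. So $X_{\ac}$ is invariant under $J$ and $J_1$, and it is zero by minimality. By Lemma~\ref{lma.d1}(i), $\Theta\in\calR(\xi)$. This proves Theorem~\ref{thm.2}.

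\subsection{Proof of Lemma~\ref{lma.g1}}

We work with $\Psi$ in place of $\Theta$. It ranges over all symmetric contractive analytic functions whose second row vanishes at $z=0$. If $\rho_1(\{0\})>0$, then at $\lambda=0$ the lower right entry of every function $\Psi$ or $\Phi$ below is kept equal to $z$. This is a change of rank one, and it does not affect the Fredholm property.

\emph{Step 1: regularisation.}
Choose $\eta>0$ and a set $E\subset\Omega$, with $(\rho+\rho_1)(\Omega\setminus E)$ small, on which $k$ and $k_1$ are bounded and $\eta\leq\theta\leq\pi-\eta$. Apply Wolff's theorem (Proposition~\ref{prp.A4}) to the products of $\chi_E$ with the functions \eqref{e2}, and multiply the resulting outer functions together. We obtain $\sigma\in QC$, non-zero a.e., with $\sigma\chi_E\in\calI_0$. For large $n$, the function
$$
\tau=\min\{1,n\abs\sigma\chi_E\}\in\calI
$$
is close to $\chi_\Omega$ in measure.

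Given $\Psi$, set to zero the diagonal entries where they are undefined. Replace $\Psi$ by a Fej\'er mean in $z$, multiplied by a constant slightly less than $1$. We get a measurable function of $\lambda$ with values in a compact convex set of symmetric matrix polynomials of norm less than $1$. Approximate it in $(\rho+\rho_1)$-measure by a continuous function on $[0,\infty]$ with values in the same set. Finally, multiply the off-diagonal entries by $\tau$; by convexity, this does not increase the norm. Functions obtained in this way are dense, so we assume that $\Psi$ is one of them.

It is convenient to treat $(\lambda,\tau,\theta)$ as independent parameters in the compact set $[0,\infty]\times[0,1]\times[\eta,\pi-\eta]$. Call a symmetric matrix function of these parameters \emph{good} if it is continuous and, at $\tau=0$, is diagonal and independent of $\theta$. By the Stone--Weierstrass theorem, a good function satisfies the hypothesis of Lemma~\ref{lma.e2} after the substitution $\tau=\tau(\lambda)$, $\theta=\theta(\lambda)$. The functions $\Psi(z)$ are good.

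\emph{Step 2: two more variables.}
For $z\in\bbT$ write
$$
(I+\Psi(z))(I-\Psi(z))^{-1}=Y+iB,
$$
with real symmetric matrices $Y>0$ and $B$. For $w=\diag(w_1,w_2)$ put
$$
A=iB+Y^{1/2}(I+w)(I-w)^{-1}Y^{1/2},\qquad\Phi(z,w_1,w_2)=I-2(A+I)^{-1}.
$$
With $L=Y^{-1/2}(I+iB)Y^{-1/2}$ we have
\begin{equation}
A+I=Y^{1/2}(I-w)^{-1}\bigl[I+L+w(I-L)\bigr]Y^{1/2}.
\label{g2}
\end{equation}
Since $\Re L>0$, the bracket is invertible for $(w_1,w_2)$ in a neighbourhood of $\overline\bbD^2$. By compactness, this neighbourhood can be taken independent of $z$ and of the parameters. So $\Phi$ is analytic in $(w_1,w_2)$ there. It is good, has norm less than $1$ on $\bbD^2$, is unitary on $\bbT^2$, and $\Phi(z,0,0)=\Psi(z)$.

A direct calculation gives
$$
D[\Phi]=\frac{2(A_{11}+A_{22}-2A_{12}\cos\theta)}{\det(A+I)},
$$
and
$$
A_{11}+A_{22}-2A_{12}\cos\theta=ic_0+c_1\frac{1+w_1}{1-w_1}+c_2\frac{1+w_2}{1-w_2}.
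$$
Here $c_0$ is real, and $c_1,c_2>0$ because $\abs{\cos\theta}<1$. These coefficients are continuous, and they do not depend on $\theta$ when $\tau=0$. By \eqref{g2}, $D[\Phi]$ is a non-vanishing multiple of
$$
(p_0+p_1)-w_2(p_0-p_1),\qquad p_0=ic_0(1-w_1)+c_1(1+w_1),\quad p_1=c_2(1-w_1).
$$
For $\abs{w_1}=1$, the number $p_0\overline{p_1}$ is purely imaginary, and $p_0$, $p_1$ do not vanish together. Hence
$$
\gamma(z,w_1)=\frac{p_0+p_1}{p_0-p_1}
$$
is unimodular and continuous in all its variables, including the parameters. For $z,w_1\in\bbT$ and $0<r\leq1$, define the good functions
$$
\Phi_r(z,w_1,w_2)=\Phi\bigl(z,\ rw_1,\ r\gamma(z,w_1)w_2\bigr).
$$
The only zero of $D[\Phi_1]$ in the disc $\abs{w_2}\leq1$ is now $w_2=1$, for all values of the parameters.

\emph{Step 3: $I-\bF\Phi_1$ is invertible a.e.\ on $\bbT^3$.}
Fix $z\in\bbT$, and consider the analytic operator function $I-\bF\Phi(z,w_1,0)$ of $w_1$. For $\abs{w_1}<1$ it is invertible, because $\norm{\Phi\bF\Phi}<1$. Indeed, $\Phi$ is a strict contraction except possibly on the line spanned by $\chi_{\{0\}}\in L^2(\rho_1)$, and $\bF$ maps this line into $L^2(\rho)$. For $\abs{w_1}=1$ the operator is Fredholm by Step~2 and Lemma~\ref{lma.e2}. By the analytic Fredholm theorem, it is invertible for all but finitely many $w_1\in\bbT$.

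Fix such a $w_1$. The function $I-\bF\Phi_1(z,w_1,w_2)$ of $w_2$ is analytic near $\overline\bbD$, Fredholm on $\overline\bbD\setminus\{1\}$, and invertible at $w_2=0$. So it is invertible for all but countably many $w_2\in\bbT$.

The set of invertibility in $\bbT^3$ is thus open and of full measure. Choose an open subset $O$ of it, of measure greater than $1-\eps/2$, on which $\norm{(I-\bF\Phi_1)^{-1}}\leq C$ for some constant $C$.

\emph{Step 4: return to one variable.}
Take $\eps'>0$ with $C\eps'<1/2$ and $8C^2\eps'<\eps/2$. Choose $r<1$ such that $\sup\norm{\Phi_r-\Phi_1}<\eps'$. Here and below the supremum is over $\bbT^3$ and the parameters. We have $\sup\norm{\Phi_r}<1$.

The function $\Phi_r$ is analytic in $w_2$. At $w_2=0$ it is analytic in $w_1$, with the value $\Psi(z)$ at $w_1=0$. So the Fourier series of $\Phi_r-\Psi$ on $\bbT^3$ contains only monomials $z^{n_0}w_1^{n_1}w_2^{n_2}$ with
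\begin{equation}
n_2>0,\qquad\text{or}\qquad n_2=0\text{ and }n_1>0 .
\label{g3}
\end{equation}
Let $\Upsilon$ be a Fej\'er mean of this series, of such high order that $\sup\norm{\Psi+\Upsilon}<1$ and $\sup\norm{\Psi+\Upsilon-\Phi_1}<\eps'$. Put
$$
\Psi_j(z)=\Psi(z)+\Upsilon(z,z^j,z^{j^2}).
$$
By \eqref{g3}, for large $j$ the second term is a polynomial which vanishes at $z=0$ to order at least $j/2$. Hence $\Psi_j$ defines an element of $\calS(\xi)$, and $\Psi_j\to\Psi$.

The image of Lebesgue measure under $z\mapsto(z,z^j,z^{j^2})$ converges weakly to Lebesgue measure on $\bbT^3$, as one checks on monomials. So, for large $j$, the set of $z\in\bbT$ with $(z,z^j,z^{j^2})\in O$ has measure greater than $1-\eps/2$. On this set $\norm{(I-\bF\Psi_j(z))^{-1}}\leq2C$, and $\Psi_j(z)$ is within $\eps'$ of a unitary operator. By \eqref{g1} and Fatou's theorem, the measure $\mu_x$ of $\Psi_j$ satisfies $\mu_x'\leq8C^2\eps'$ a.e.\ on this set. Therefore $\ac(\mu_x)<\eps$.

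Finally, Step~1 preserves the reality of the coefficients. For real $\Psi$, conjugating $z$, $w_1$ and $w_2$ conjugates $A$, $\gamma$ and $\Phi_r$. So $\Upsilon$ and $\Psi_j$ have real coefficients. \qed

\section{The cubic Szeg\H{o} flow}\label{sec.h}

\begin{proof}[Proof of Theorem~\ref{thm.4}]
Let $(X,R,\alpha,J,J_1)$ be the system of the initial value, and consider the system $(X,R,\alpha,e^{itR}J,e^{itR_1}J_1)$. For the new system, $T$ and $q$ become
$$
T_t=e^{itR_1}Te^{-itR},\qquad q_t=e^{itR}q .
$$
By \eqref{A1}, the solution is $\alpha_n(t)=(T_t^n\alpha,q_t)$. Let $P_0$ and $P_1$ be the projections in $Z$ onto $L^2(\rho)$ and $L^2(\rho_1)$. The operator $V$ becomes
$$
e^{itN(I-P_0)}Ve^{-itN(I-P_1)}=e^{-itNP_0}Ve^{itNP_1},
$$
so the new transfer function is $\Theta_t=\diag(e^{-i\lambda t},1)\,\Theta\diag(1,e^{i\lambda t})$. By Lemma~\ref{lma.c2}, $\alpha(t)$ is the sequence \eqref{a4} of the datum $(\xi,\Theta_t)$. The flow preserves the $\ell^2$ norm, so Theorem~\ref{thm.1} shows that $(\xi,\Theta_t)$ is the spectral datum of $\alpha(t)$.

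(i) Let a torus, with one circle for each positive atom of $\rho+\rho_1$, act by rotating the corresponding inner functions. By Theorem~\ref{thm.3}, this action preserves $\calR(\xi)$. By Theorem~\ref{thm.2}, the orbit of $\Theta$ gives a continuous map from the torus to $\ell^2$. The solution is the restriction of this map to a one-parameter subgroup, and so it is almost periodic.

(ii) The functions $\alpha\mapsto((R-s)^{-1}\alpha,\alpha)$ are continuous (Proposition~\ref{prp.A1}) and invariant, and countably many of them determine $\xi_\alpha$. So an ergodic measure is carried by $\{0\}$ or by one isospectral set. In the second case, by Theorem~\ref{thm.2} and the Lusin--Souslin theorem, \eqref{a4} is a Borel isomorphism from $\calR(\xi)$ onto this set.

The map $\Theta\mapsto\{2^{-n}(a_n,b_n,d_n)\}$ embeds $\calS(\xi)$ as a bounded subset of a Hilbert sum of $L^2$ spaces, where the flow is a strongly continuous unitary group. The covariance operator $\int(\cdot,v)v$ of the transported measure is trace class and commutes with the group. Hence the closure of its range, which carries the measure, is spanned by eigenvectors of the group. On this subspace the strong closure of the group is a compact abelian group. An ergodic measure is then the invariant measure on one orbit of this compact group.
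\end{proof}

\section{Examples}\label{sec.i}

\subsection{A datum with $b\neq0$}

Let $\xi$ vanish on $[1,\infty)$, be smooth with values in $(0,\frac14]$ on $(0,1)$, and tend to zero as $\lambda\to1$. For a smooth real function $\psi$ on $(0,1)$ put
$$
\Theta=\begin{pmatrix}\cos\psi&z\sin\psi\\ \sin\psi&-z\cos\psi\end{pmatrix}.
$$
This datum is real and piecewise smooth, and $D=1-2z\sin\psi\cos\pi\xi+z^2$. By Theorem~\ref{thm.3}, it comes from a Hankel operator, which is then self-adjoint, if and only if
$$
\sin\psi(\lambda)\cos\pi\xi(\lambda)\quad\text{is constant on }(0,1).
$$

\subsection{Failure of surjectivity for pure point spectrum}

Let $p(x)=2-(1+2x)^{-1}$, and put $\mu_n=p(e^{2n})$, $\lambda_n=p(e^{2n+1})$ for $n\in\bbZ$. These points accumulate at $1$ and $2$. Let $\xi$ be the characteristic function of $\bigcup_n[\mu_n,\lambda_n]$.

\begin{proposition}
For this $\xi$, the measures $\rho$ and $\rho_1$ are carried by $\{\lambda_n\}$ and $\{\mu_n\}$. The datum $a(\lambda_n,z)=d(\mu_n,z)=(-1)^n$ does not come from a Hankel operator. The datum $\Theta=I$ does, and the corresponding solution of the cubic Szeg\H{o} equation is not almost periodic in $\ell^2$.
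\end{proposition}

\begin{proof}
We have $\Delta(s)=\prod_n(\lambda_n-s)/(\mu_n-s)$. Let $\gamma$ be the M\"obius map with $\gamma(p(x))=p(e^2x)$. On $[1,2]$ its derivative decreases from $e^2$ to $e^{-2}$, and
$$
\gamma(s)-\gamma(s')=(s-s')\sqrt{\gamma'(s)\gamma'(s')}.
$$
Hence $\Delta\circ\gamma=\kappa\Delta$, where $\kappa=\prod_n(\gamma'(\lambda_n)/\gamma'(\mu_n))^{1/2}\in(e^{-2},1)$. It follows that, for $s\in[1,2]$,
$$
\rho(\{\gamma(s)\})=\kappa^{-1}\gamma'(s)\rho(\{s\}),\qquad
\rho_1(\{\gamma(s)\})=\kappa\gamma'(s)\rho_1(\{s\}).
$$
So there are no atoms at $1$ and $2$, and $\rho_1(\{\mu_n\})$ decays exponentially as $\abs n\to\infty$.

By \eqref{a2}, the matrix of $F$ in the natural orthonormal bases is
$$
F_{jn}=\frac{\sqrt{\rho_1(\{\mu_j\})\rho(\{\lambda_n\})}}{\lambda_n-\mu_j}.
$$
By the formulas above it depends only on $j-n$. So the Fourier transform turns $F$ into multiplication by a real-analytic unimodular function $f$ on $\bbT$, none of whose Fourier coefficients vanishes.

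For the alternating datum, $X=L^2(\rho)$, and $W=F^*dFa$ becomes multiplication by $\overline{f(\zeta)}f(-\zeta)$. This function is not constant, since $f$ is neither even nor odd. So $W$ is purely absolutely continuous. As $R\geq I$, Lemma~\ref{lma.d1}(ii) shows that the datum is not in $\calR(\xi)$.

For $\Theta=I$ we have $W=I$, so $\Theta\in\calR(\xi)$; this is one of the operators of \cite{GP15}. The numbers $p(e^n)$, $n\in\bbZ$, are rationally independent. Indeed, $e$ is transcendental, $p(1)\neq0$, and the rational functions $p(x^n)$, $n\neq0$, have their poles on distinct circles. By Kronecker's theorem, $\Theta_t$ converges to the alternating datum along some sequence of times. Along this sequence $\alpha(t)$ converges coefficientwise, and by Theorem~\ref{thm.1}(ii) the limit has strictly smaller norm. So the orbit is not relatively compact.
\end{proof}

\appendix
\section{Background information}

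\subsection*{Unbounded Hankel operators}

An anti-linear operator $H$ is called self-adjoint if it is self-adjoint for the real part of the inner product. In particular, $(Hf,g)=(Hg,f)$ on its domain.

\begin{proposition}[\cite{GP23}]\label{prp.A1}
Let $\alpha\in\ell^2$. Then $H$ and $K$ are self-adjoint, have the same domain, and have the finite sequences as a core. The operator $R=H^2$ depends continuously on $\alpha$ in the strong resolvent sense. The cubic Szeg\H{o} flow extends to a continuous norm-preserving flow on $\ell^2$, given by
\begin{equation}
\alpha_n(t)=\bigl((e^{-itR}e^{itR_1}S^*)^ne^{-itR}\alpha,\ e_0\bigr).
\label{A1}
\end{equation}
\end{proposition}

For smooth solutions, \eqref{A1} is due to G\'erard and Grellier \cite{GG15}.

\subsection*{Rank one perturbations}

For the following facts see \cite[Chapters~11--12]{SimonTI} and \cite{GP15}. If $\xi\in\Xi$, then $1-1/\Delta$ and $\Delta-1$ are the Cauchy transforms of positive measures $\rho$, $\rho_1$ on $[0,\infty)$, each of mass $\int\xi\,d\lambda$. Since $m<1$ on the negative half-line, $\int\lambda^{-1}d\rho\leq1$. So the operator $\lambda-(\cdot,\1)\1$ in $L^2(\rho)$ is non-negative. It has the cyclic vector $\1$ with the spectral measure $\rho_1$, and the spectral shift function of the pair is $\xi$.

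The unitary operator $F$ which diagonalises it and satisfies $F\1=\1$ commutes with complex conjugation, and \eqref{a2} is the resolvent identity. The inequality $F^*\lambda F\leq\lambda$ shows that $F_1$ is a contraction. The mutual singularity of the singular parts of $\rho$ and $\rho_1$ is the Aronszajn--Donoghue theorem.

\subsection*{Three further results}

\begin{proposition}[Pearson's theorem, unitary version; {\cite{Pearson}, \cite[Chapter~6]{Ya}}]\label{prp.A2}
Let $U_0$ and $U$ be unitary operators in two Hilbert spaces, and let $L$ be a bounded operator such that $UL-LU_0$ is trace class. If $f$ lies in the absolutely continuous subspace of $U_0$, then $U^{-n}LU_0^nf$ converges, as $n\to\infty$, to an element of the absolutely continuous subspace of $U$.
\end{proposition}

\begin{proposition}[{\cite[Theorem~VI.4.1]{SNF}}]\label{prp.A3}
Let $V$ be unitary in $X'\oplus\calE$, let $P$ be the projection onto $X'$, and suppose that $PV|_{X'}$ is completely non-unitary. If the function \eqref{b1} extends analytically across an open arc of $\bbT$ and is unitary on it, then $I-\zeta PV|_{X'}$ is invertible for all $\zeta$ in this arc.
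\end{proposition}

Here \eqref{b1} coincides, up to a constant unitary summand, with the characteristic function of the adjoint of $PV|_{X'}$.

\begin{proposition}[Wolff \cite{Wolff}]\label{prp.A4}
For every $f\in L^\infty(\bbR)$ there is an outer function $\sigma\in QC\cap H^\infty$ such that $\sigma f\in QC$.
\end{proposition}

In \cite{Wolff} this is stated on the circle, with $QC=(H^\infty+C)\cap\overline{(H^\infty+C)}$. Hartman's theorem \cite[Chapter~1]{Peller} and a conformal map give the form used here.

\end{document}
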